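\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\lset}{\mathcal{L}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\AN}{\textnormal{\textsf{Achromatic Number}}}
\newcommand{\DkS}{\textnormal{\textsf{Densest $k$-Subgraph}}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PP}{\mathsf{P}}

\title{Polynomial Hardness of Approximation for the Achromatic Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The achromatic number $\psi(G)$ of a graph $G$ is the largest number of colors in a proper coloring of $G$ in which every two colors meet on some edge. We prove that, for every $\eps>0$, it is $\NP$-hard to approximate $\psi(G)$ to within factor $n^{1/4-\eps}$ in $n$-vertex graphs. The previous lower bounds were $2-\eps$ assuming $\PP\neq\NP$, and a fractional power of $\log n$ under stronger assumptions, so even a logarithmic approximation had not been ruled out. Our reduction is deterministic. It starts directly from satisfiability and does not use the PCP theorem.

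We also show that, in bipartite graphs, no efficient algorithm achieves factor $2^{(\log n)^{1-\eps}}$, unless 3SAT on $n$ variables can be solved in time $O(2^{n^{1-\gamma}})$ for some constant $\gamma>0$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies the approximability of the achromatic number of a graph. For more than two decades, the known algorithms for this problem have had nearly linear approximation factors, while the known lower bounds have been sub-logarithmic. In particular, it has been open whether the problem has a polylogarithmic, or even an $n^{o(1)}$, approximation. We resolve this question in the negative, assuming only that $\PP\neq\NP$. We first describe the problem and its history, and then turn to our results and the ideas behind them.

\paragraph{Achromatic Number.}
A \emph{complete coloring} of a graph $G$ is a partition of $V(G)$ into non-empty independent sets, called \emph{color classes}, such that every two classes are joined by an edge. In other words, it is a proper coloring in which no two colors can be merged. The \emph{achromatic number} $\psi(G)$ is the largest number of classes in a complete coloring of $G$. In the \AN{} problem, we are given an $n$-vertex graph and seek a complete coloring with as many classes as possible.

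The parameter goes back to the work of Harary, Hedetniemi and Prins~\cite{HHP67} on graph homomorphisms. Yannakakis and Gavril~\cite{YG80} showed that computing it is $\NP$-hard, and this remains true for trees~\cite{CE97}. The first sublinear approximation, with factor $O(n/\sqrt{\log n})$, is due to Chaudhary and Vishwanathan~\cite{CV01}. Kortsarz and Krauthgamer~\cite{KK01} improved the factor to $O(n\log\log n/\log n)$, and proved that factor $2-\eps$ is $\NP$-hard to achieve. The first super-constant lower bound, $(\log n)^{1/4-\eps}$, was obtained by Kortsarz and Shende~\cite{KS03}, assuming that $\NP$ has no randomized quasi-polynomial time algorithms.

The variant in which the classes need not be independent is well understood. Halld\'orsson, Kortsarz, Radhakrishnan and Sivasubramanian~\cite{HKRS07} showed that its approximation threshold is $\Theta(\sqrt{\log n})$, unless $\NP\subseteq\mathsf{RTIME}(n^{O(\log\log n)})$. We are not aware of any earlier lower bound for \AN{} that grows faster than $\sqrt{\log n}$, under any assumption.

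Our main result (Theorem~\ref{thm: main}) is that it is $\NP$-hard to distinguish graphs with $\psi(G)\geq n^{1-\eps}$ from graphs with $\psi(G)\leq n^{3/4+\eps}$. Hence, for every $\eps>0$, \AN{} is $\NP$-hard to approximate to within factor $n^{1/4-\eps}$. We do not know whether the exponent $1/4$ is optimal.

\paragraph{Bipartite Graphs.}
For bipartite graphs, Kortsarz and Shende~\cite{KS03,KS07} gave an $O(n^{4/5})$-approximation algorithm, and their $(\log n)^{1/4-\eps}$ lower bound already holds in this setting. The graphs in our main reduction are not bipartite, so we treat this case separately, by a reduction from \DkS{}. Together with a theorem of Manurangsi~\cite{Man17}, it rules out factor $2^{(\log n)^{1-\eps}}$ for every $\eps>0$ (Corollary~\ref{cor: bipartite}). This second result needs a stronger assumption than the first: that there is no $\gamma>0$ for which 3SAT on $n$ variables can be solved in time $O(2^{n^{1-\gamma}})$.

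\subsection{Overview of the Results and Techniques}

\paragraph{Hardness in General Graphs.}
Given a CNF formula $\varphi$, consider the matching that joins every literal to its negation. Its maximal independent sets are the truth assignments. We take many copies of this matching, and would like each copy to contribute one color class, namely a satisfying assignment. The difficulty is that a color class may combine literals from many copies, and that the adjacency of two classes is witnessed by a single edge, which cannot check the whole formula.

We index the copies by the \emph{lines} of a set system on $m$ \emph{points}. Every line has one point for each clause of $\varphi$. A literal on a line \emph{removes} the points of the clauses that it satisfies, and \emph{retains} the other points of the line. Two literals on different lines are adjacent if and only if they retain no common point. A satisfying assignment removes all points of its line. Since two lines share at most one point, a satisfiable formula yields one color class per line.

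Suppose now that $\varphi$ is unsatisfiable. All literals of an independent set that lies on one line retain a common point, the point of a falsified clause. If the lines form no triangles, then independent sets that meet several lines also retain a common point. Two color classes that retain the same point can only be joined by a matching edge. There are just $n/2$ such edges, and this limits the number of classes to $m+\sqrt{mn}$. The gap comes from the fact that a triangle-free system may have almost $m^2$ lines, so that $m$ is close to $\sqrt n$.

Such set systems are classical. They come from the construction of Ruzsa and Szemer\'edi~\cite{RS78}, which rests on the progression-free sets of Behrend~\cite{Beh46} and was extended to long lines by Erd\H{o}s, Frankl and R\"odl~\cite{EFR86}. The closest use of them in a reduction that we know of is the packing lemma of Dell and van Melkebeek~\cite{DvM14}, which places many instances in one small graph in order to prove lower bounds on sparsification. We include a proof of the version that we need.

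\paragraph{Hardness in Bipartite Graphs.}
Here we start from a graph $H$ that either has a $k$-clique, or has only sparse $k$-vertex subgraphs. We turn it into a Cayley graph $Q$ that consists of many overlapping copies of $H$. In the first case, disjoint cliques of size about $k/2$ cover half of $Q$. In the second case, all large subgraphs of $Q$ are sparse. The graph $Q$ is an explicit version of a random construction of Chuzhoy, Dalirrooyfard, Grinberg and Tan~\cite[Section~5]{CDGT22}, which builds on work of Khanna, Linial and Safra~\cite{KLS00}; see also~\cite{CGV98} for a related embedding into circulant graphs. We analyze it directly, by counting common neighbors. We then take the bipartite double cover of $Q$, and add a separate gadget that joins color classes coming from different cliques.

\paragraph{Organization.}
Section~\ref{sec: prelim} fixes notation and gives two elementary bounds on the achromatic number. Section~\ref{sec: general} proves the hardness result for general graphs, and Section~\ref{sec: bipartite} proves the one for bipartite graphs.

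\section{Preliminaries}\label{sec: prelim}

Logarithms are binary, and $[t]$ stands for $\{1,\ldots,t\}$. Graphs have no loops or parallel edges. An algorithm is \emph{efficient} if it is deterministic and runs in polynomial time.

\subsection{General Notation}

For a graph $G$ and a set $U\subseteq V(G)$, we write $G[U]$ for the induced subgraph and $e_G(U)$ for its number of edges. Two disjoint vertex sets are \emph{adjacent} if some edge has one endpoint in each of them. Our lower bounds hold even for algorithms that only estimate the value $\psi(G)$, without producing a coloring.

\begin{definition}[Containers]
Sets $A_1,\ldots,A_T\subseteq V(G)$ form a \emph{family of containers} for $G$ if every independent set of $G$ is a subset of at least one of them.
\end{definition}

\subsection{Auxiliary Lemmas}

We obtain lower bounds on $\psi(G)$ from the following standard fact.

\begin{observation}\label{obs: extend}
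If $G$ contains $t$ disjoint non-empty independent sets that are pairwise adjacent, then $\psi(G)\geq t$.
\end{observation}

\begin{proof}
Process the vertices outside these sets one at a time. If the current vertex $v$ has no neighbor in one of the current sets, add $v$ to that set. Otherwise, make $\{v\}$ a new set. The sets remain independent and pairwise adjacent, and in the end they partition $V(G)$.
\end{proof}

We obtain upper bounds from containers.

\begin{lemma}\label{lem: containers}
Let $A_1,\ldots,A_T$ be a family of containers for $G$. Then there are pairwise disjoint, possibly empty, sets $V_1\subseteq A_1,\ldots,V_T\subseteq A_T$, such that
\[
\psi(G)\leq T+\sum_{i=1}^T\sqrt{2e_G(V_i)}.
\]
\end{lemma}

\begin{proof}
Fix a complete coloring with $\psi(G)$ classes, and assign every class to one container that includes it. Let $t_i$ be the number of classes assigned to $A_i$, and let $V_i$ be their union. Every two of these classes are adjacent, so $e_G(V_i)\geq\binom{t_i}{2}$. If $t_i\geq1$, this gives $(t_i-1)^2\leq 2e_G(V_i)$. Thus $t_i\leq 1+\sqrt{2e_G(V_i)}$ in all cases, and we sum over $i$.
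\end{proof}

\section{Hardness of \AN{} in General Graphs}\label{sec: general}

The goal of this section is to prove our main result.

\begin{theorem}\label{thm: main}
For every constant $0<\eps<1/8$, there is an efficient algorithm that, given a CNF formula $\varphi$, constructs a graph $G$ with the following properties, where $n=|V(G)|$:
\begin{itemize}
\item if $\varphi$ is satisfiable, then $\psi(G)\geq n^{1-\eps}$; and
\item if $\varphi$ is unsatisfiable, then $\psi(G)\leq n^{3/4+\eps}$.
\end{itemize}
\end{theorem}

The ratio of the two bounds is $n^{1/4-2\eps}$, and $\eps$ may be arbitrarily small. This gives the following corollary.

\begin{corollary}\label{cor: main}
Unless $\PP=\NP$, there is no constant $\eps>0$ for which \AN{} has an efficient $n^{1/4-\eps}$-approximation algorithm.
\end{corollary}

The reduction is built on the following combinatorial object.

\begin{definition}[Triangle-Free Line System]
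Let $\ell\geq2$. A \emph{triangle-free $\ell$-line system} is a pair $(P,\lset)$, where $P$ is a finite set of \emph{points} and $\lset$ is a non-empty family of $\ell$-element subsets of $P$, called \emph{lines}, such that:
\begin{enumerate}
\item[(P1)] every two distinct lines have at most one common point; and
\item[(P2)] every three distinct lines that pairwise intersect have a common point.
\end{enumerate}
\end{definition}

We need two lemmas. The first provides line systems with a nearly quadratic number of lines.

\begin{lemma}\label{lem: lines}
For all integers $\ell,R\geq2$ and $d\geq1$, there is a triangle-free $\ell$-line system $(P,\lset)$ with $|P|=d\cdot(\ell R)^{d+2}$ and $|\lset|=d\cdot R^{2d+2}$. It can be constructed in time polynomial in $|P|+|\lset|$.
\end{lemma}

The second lemma is the core of the proof.

\begin{lemma}\label{lem: reduction}
There is an efficient algorithm whose input is a CNF formula $\varphi$ with $\ell$ variables and $\ell$ clauses, together with a triangle-free $\ell$-line system $(P,\lset)$, and whose output is a graph $G$ on $n=2\ell\cdot|\lset|$ vertices, such that:
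\begin{itemize}
\item if $\varphi$ is satisfiable, then $\psi(G)\geq|\lset|$; and
\item if $\varphi$ is unsatisfiable, then $\psi(G)\leq |P|+\sqrt{|P|\cdot n}$.
\end{itemize}
\end{lemma}

The two lemmas are proved in Sections~\ref{subsec: lines} and~\ref{subsec: reduction}, respectively. We first derive the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $d=\lceil 2/\eps\rceil$, so $d\geq16$. By repeating clauses and adding unused variables, we may assume that $\varphi$ has exactly $\ell$ variables and $\ell$ clauses, for some $\ell\geq d$. Set $R=\ell^d$. Let $(P,\lset)$ be the system given by Lemma~\ref{lem: lines}, and let $G$ be the graph given by Lemma~\ref{lem: reduction}. Since $d$ is a constant, the construction is efficient.

We have $n=2\ell d\cdot R^{2d+2}$, and therefore
\begin{equation}\label{eq: R}
R^{d+1}\leq\sqrt n\qquad\text{and}\qquad 2\ell\leq R\leq n^{1/(2d)}.
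\end{equation}
If $\varphi$ is satisfiable, then
\[
\psi(G)\geq|\lset|=\frac{n}{2\ell}\geq n^{1-1/(2d)}\geq n^{1-\eps}.
\]

Assume now that $\varphi$ is unsatisfiable. Using $d\leq R$, $\ell^{d+2}\leq R^2$ and (\ref{eq: R}), we get
\[
|P|=d\cdot\ell^{d+2}\cdot R^{d+2}\leq R^{4}\cdot R^{d+1}\leq n^{1/2+2/d}.
\]
In particular $|P|\leq n$. Since (\ref{eq: R}) also gives $2\leq n^{1/d}$, we conclude that
\[
\psi(G)\leq 2\sqrt{|P|\cdot n}\leq 2n^{3/4+1/d}\leq n^{3/4+2/d}\leq n^{3/4+\eps}.\qedhere
\]
\end{proof}

A better line system would not increase the exponent $1/4$ obtained from Lemma~\ref{lem: reduction}. Indeed, Property (P1) implies $|\lset|\cdot\binom{\ell}{2}\leq\binom{|P|}{2}$, so $|P|\geq\sqrt n$ whenever $\ell\geq3$.

\subsection{Proof of Lemma~\ref{lem: reduction}}\label{subsec: reduction}

Let $x_1,\ldots,x_\ell$ be the variables of $\varphi$, and let $\Lambda=\{x_1,\neg x_1,\ldots,x_\ell,\neg x_\ell\}$ be the set of literals. We view the clauses $C_1,\ldots,C_\ell$ as subsets of $\Lambda$. For every line $L\in\lset$, fix an arbitrary numbering $L(1),\ldots,L(\ell)$ of its points.

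\subsubsection{The Construction}

The vertex set of $G$ is $\lset\times\Lambda$, so $n=2\ell\cdot|\lset|$. We say that vertex $v=(L,\lambda)$ \emph{lies on} the line $L$. The set of points that it \emph{retains} is
\[
\Gamma(v)=\{L(j)\mid j\in[\ell],\ \lambda\notin C_j\}\subseteq L.
\]
The graph has edges of two kinds.
\begin{itemize}
\item \emph{Inner edges.} For every line $L$ and variable $x_i$, we join $(L,x_i)$ to $(L,\neg x_i)$.
\item \emph{Outer edges.} We join two vertices $v,v'$ that lie on distinct lines if and only if $\Gamma(v)\cap\Gamma(v')=\emptyset$.
\end{itemize}
The inner edges form a perfect matching, so there are exactly $n/2$ of them. Clearly, $G$ can be constructed efficiently.

\subsubsection{The Satisfiable Case}

Fix a satisfying assignment, and let $\Lambda^*\subseteq\Lambda$ be the set of literals that it makes true. For every line $L$, let $S_L=\{L\}\times\Lambda^*$. These sets are non-empty and disjoint. Each of them is independent, because $\Lambda^*$ contains no literal together with its negation, and outer edges only join distinct lines.

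\begin{observation}\label{obs: adjacent}
For every two distinct lines $L,L'$, the sets $S_L$ and $S_{L'}$ are adjacent.
\end{observation}

\begin{proof}
By Property (P1), there is an index $j\in[\ell]$ with $L\cap L'\subseteq\{L(j)\}$. Since clause $C_j$ is satisfied, there is a literal $\lambda\in\Lambda^*\cap C_j$. Let $v=(L,\lambda)$ and $v'=(L',\lambda)$. Then $\Gamma(v)\cap\Gamma(v')\subseteq L\cap L'\subseteq\{L(j)\}$, while $L(j)\notin\Gamma(v)$. Hence $\Gamma(v)\cap\Gamma(v')=\emptyset$, and an outer edge joins $v\in S_L$ to $v'\in S_{L'}$.
\end{proof}

Observation~\ref{obs: extend} now gives $\psi(G)\geq|\lset|$.

\subsubsection{The Unsatisfiable Case}

For every point $p\in P$, let $A_p=\{v\in V(G)\mid p\in\Gamma(v)\}$.

\begin{claim}\label{claim: containers}
If $\varphi$ is unsatisfiable, then $\{A_p\}_{p\in P}$ is a family of containers for $G$.
\end{claim}

\begin{proof}
Let $I$ be a non-empty independent set of $G$, and let $\lset_I$ be the set of lines on which its vertices lie. We distinguish two cases.

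\emph{Case 1: $\lset_I$ consists of a single line $L$.} Write $I=\{L\}\times\Lambda'$. Since $I$ spans no inner edge, $\Lambda'$ contains no literal together with its negation. Hence some assignment makes all literals of $\Lambda'$ true. This assignment falsifies some clause $C_j$, so $\Lambda'\cap C_j=\emptyset$. Every vertex of $I$ therefore retains the point $L(j)$, that is, $I\subseteq A_{L(j)}$.

\emph{Case 2: $|\lset_I|\geq2$.} Since $I$ spans no outer edge,
\begin{equation}\label{eq: meet}
\Gamma(v)\cap\Gamma(v')\neq\emptyset\quad\text{for all $v,v'\in I$ that lie on distinct lines.}
\end{equation}
In particular, the lines of $\lset_I$ pairwise intersect. Fix two of them, and let $p$ be their common point, which is unique by Property (P1). By Property (P2), every other line of $\lset_I$ contains a point that lies on both of these lines, and this point can only be $p$. So all lines of $\lset_I$ contain $p$. By Property (P1) again, every two of them intersect exactly in $\{p\}$.

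Consider now any $v\in I$, and choose $v'\in I$ on a different line. Then $\Gamma(v)\cap\Gamma(v')\subseteq\{p\}$, and (\ref{eq: meet}) implies that $p\in\Gamma(v)$. Hence $I\subseteq A_p$.
\end{proof}

Let $\{V_p\}_{p\in P}$ be the disjoint sets that Lemma~\ref{lem: containers} provides for this family. All vertices of $V_p$ retain the point $p$, so $G[V_p]$ has no outer edges. As the sets $V_p$ are disjoint, $\sum_{p}e_G(V_p)$ is at most the number of inner edges, which is $n/2$. By the Cauchy--Schwarz inequality,
\[
\psi(G)\leq|P|+\sum_{p\in P}\sqrt{2e_G(V_p)}\leq |P|+\sqrt{|P|\cdot\sum_{p\in P}2e_G(V_p)}\leq|P|+\sqrt{|P|\cdot n}.
\]
This proves Lemma~\ref{lem: reduction}.

\subsection{Proof of Lemma~\ref{lem: lines}}\label{subsec: lines}

We follow the construction of~\cite{Beh46,RS78,EFR86}, with a paraboloid in place of Behrend's sphere. For an integer $t\geq1$, define the box
\[
B_t=\{0,\ldots,tR-1\}^d\times\{0,\ldots,tdR^2-1\}\subseteq\mathbb{Z}^{d+1},
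\]
so that $|B_t|=t^{d+1}\cdot dR^{d+2}$. The set of \emph{directions} is
\[
D=\left\{(w,\|w\|^2)\ \middle|\ w\in\{0,\ldots,R-1\}^d\right\}\subseteq B_1,
\]
where $\|\cdot\|$ is the Euclidean norm. Note that $|D|=R^d$.

\begin{observation}\label{obs: convex}
If $b,b',b''\in D$ and $b=\mu b'+(1-\mu)b''$ for some $0<\mu<1$, then $b'=b''$.
\end{observation}

\begin{proof}
Let $w,w',w''$ consist of the first $d$ coordinates of $b,b',b''$, respectively. Then $w=\mu w'+(1-\mu)w''$, and comparing the last coordinates gives
\[
0=\mu\|w'\|^2+(1-\mu)\|w''\|^2-\|\mu w'+(1-\mu)w''\|^2=\mu(1-\mu)\|w'-w''\|^2.
\]
So $w'=w''$, and hence $b'=b''$.
\end{proof}

We let $P=[\ell]\times B_\ell$, so $|P|=d(\ell R)^{d+2}$. We call $j$ the \emph{position} of a point $(j,y)\in P$. For every $a\in B_1$ and $b\in D$, the family $\lset$ contains the line
\[
L_{a,b}=\{(j,\ a+(j-1)b)\mid j\in[\ell]\}.
\]
Each vector $a+(j-1)b$ is a sum of at most $\ell$ vectors of $B_1$, so it belongs to $B_\ell$. Thus $L_{a,b}$ is a subset of $P$ with exactly one point in each position.

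Any two distinct points $(i,x),(j,y)$ of $L_{a,b}$ determine its direction $b=(y-x)/(j-i)$, and then also $a=x-(i-1)b$. This proves Property (P1), and shows that $|\lset|=|B_1|\cdot|D|=dR^{2d+2}$.

For Property (P2), suppose that three distinct lines pairwise intersect but have no common point. Their three intersection points are then distinct, and every two of these points lie on one of the three lines. Hence the three points have distinct positions. Denote them by $(i,x),(j,y),(k,z)$, where $i<j<k$. Let $b'$ be the direction of the line through the first two points, $b''$ the direction of the line through the last two, and $b$ the direction of the remaining line. Then
\[
(k-i)b=z-x=(y-x)+(z-y)=(j-i)b'+(k-j)b''.
\]
Observation~\ref{obs: convex}, applied with $\mu=(j-i)/(k-i)$, gives $b'=b''$. Two of the three lines thus have the same direction and share the point $(j,y)$, so they coincide, a contradiction. This proves Lemma~\ref{lem: lines}, and with it Theorem~\ref{thm: main}.

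\section{Reduction from \DkS{} to \AN{} in Bipartite Graphs}\label{sec: bipartite}

We say that a graph $H$ is \emph{$(k,\delta)$-sparse} if every set of $k$ vertices of $H$ spans at most $\delta\binom k2$ edges. The main result of this section is the following unconditional reduction.

\begin{theorem}\label{thm: bipartite}
There is an efficient algorithm that, given an $N$-vertex graph $H$ with at least one edge and an integer $2\leq k\leq N$, computes an integer $M=O(N^4)$ and a bipartite graph $G$ with at most $4M$ vertices, such that:
\begin{itemize}
\item if $H$ contains a $k$-clique, then $\psi(G)\geq M/2$; and
\item if $H$ is $(k,\delta)$-sparse for some $0<\delta\leq1$, then $\psi(G)\leq40\delta^{1/10}M$.
\end{itemize}
\end{theorem}

We combine it with a theorem of Manurangsi, in the form stated in the revised arXiv version of~\cite{Man17}. The \emph{Almost-Exponential Time Hypothesis} (Almost-ETH) asserts that there is no constant $\gamma>0$ for which 3SAT on $n$ variables can be solved in time $O(2^{n^{1-\gamma}})$.

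\begin{theorem}[\cite{Man17}]\label{thm: manurangsi}
Assume Almost-ETH, and let $0<\eps<1$ be a constant. Then no efficient algorithm, given an $N$-vertex graph $H$ and an integer $k\leq N$, distinguishes the case where $H$ contains a $k$-clique from the case where $H$ is $(k,\delta)$-sparse for $\delta=2^{-(\log N)^{1-\eps}}$.
\end{theorem}

\begin{corollary}\label{cor: bipartite}
Assume Almost-ETH, and let $0<\eps<1$ be a constant. Then \AN{} has no efficient $2^{(\log n)^{1-\eps}}$-approximation algorithm in $n$-vertex bipartite graphs.
\end{corollary}

\begin{proof}
Consider the problem from Theorem~\ref{thm: manurangsi} with parameter $\eps/2$. Instances in which $k=1$, or $H$ has no edges, or $N$ is bounded by a constant can be decided directly. To every other instance we apply Theorem~\ref{thm: bipartite}. The ratio of the two bounds on $\psi(G)$ is $\frac1{80}\cdot2^{(\log N)^{1-\eps/2}/10}$. Since $n=O(N^4)$, this ratio exceeds $2^{(\log n)^{1-\eps}}$ for large enough $N$. An approximation algorithm with this factor would therefore distinguish the two cases.
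\end{proof}

It remains to prove Theorem~\ref{thm: bipartite}. We construct and analyze an auxiliary graph $Q$ in Section~\ref{subsec: Q}, and obtain $G$ from it in Section~\ref{subsec: finish}.

\subsection{Auxiliary Graph $Q$}\label{subsec: Q}

As in~\cite{KLS00,CDGT22}, we embed $H$ in an abelian group and take all of its translates. Choose a prime $p$ with $\max\{N,5\}\leq p\leq2\max\{N,5\}$, and identify $V(H)$ with a subset of $\F_p$. Let $M=p^4$. For $u\in V(H)$, let $f(u)=(u,u^2,u^3,u^4)\in\F_p^4$. Since $p>4$, Newton's identities show that a multiset of $r\leq4$ elements of $\F_p$ is determined by its first $r$ power sums. Hence, for every $r\leq 4$,
\begin{equation}\label{eq: sidon}
\sum_{i=1}^rf(u_i)=\sum_{i=1}^rf(v_i)\quad\Longrightarrow\quad\{u_1,\ldots,u_r\}=\{v_1,\ldots,v_r\}\ \text{ as multisets.}
\end{equation}
The case $r=2$ shows that a non-zero vector equals $f(u)-f(v)$ for at most one ordered pair $(u,v)$.

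The vertex set of $Q$ is $\F_p^4$. Two vertices $x,y$ are adjacent if $x-y=f(u)-f(v)$ for some adjacent vertices $u,v$ of $H$. For $z\in\F_p^4$ and $\sigma\in\{1,-1\}$, the \emph{copy} indexed by $(z,\sigma)$ is the set $\{z+\sigma f(u)\mid u\in V(H)\}$.

\begin{observation}\label{obs: copies}
Every copy induces a subgraph of $Q$ that is isomorphic to $H$. Moreover, for every two distinct vertices $x,y$ of $Q$:
\begin{itemize}
\item at most two copies contain both $x$ and $y$; and
\item for all but at most four common neighbors $w$ of $x$ and $y$, some copy contains $x$, $y$ and $w$.
\end{itemize}
\end{observation}

\begin{proof}
Suppose $x=z+\sigma f(u)$ and $y=z+\sigma f(v)$, with $u\neq v$. Then $\sigma(x-y)=f(u)-f(v)$, and this representation is unique. So $x$ and $y$ are adjacent in $Q$ exactly when $u$ and $v$ are adjacent in $H$. Furthermore, $x$, $y$ and $\sigma$ determine $u$, and hence $z$. This proves the first two assertions.

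Let $w$ be a common neighbor of $x$ and $y$. Write $w-x=f(a)-f(b)$ and $y-w=f(c)-f(d)$, where $a\neq b$ and $c\neq d$. If $b=c$, then $x,w,y$ all lie in the copy indexed by $(x+f(a),-1)$. If $a=d$, then they all lie in the copy indexed by $(x-f(b),1)$. In the remaining case, $\{a,c\}$ and $\{b,d\}$ are disjoint, and
\[
y-x=f(a)+f(c)-f(b)-f(d).
\]
Fix one common neighbor of this last kind, if there is any, and let $w'$ be another, with parameters $a',b',c',d'$. By (\ref{eq: sidon}), the multisets $\{a,c,b',d'\}$ and $\{a',c',b,d\}$ are equal. Since $\{a,c\}$ and $\{b,d\}$ are disjoint, this forces $\{a',c'\}=\{a,c\}$ and $\{b',d'\}=\{b,d\}$. So $w'=x+f(a')-f(b')$ takes at most four values.
\end{proof}

We now set $h=\lceil k/2\rceil$ and $T=\lceil M/(2h)\rceil$. Since $k\leq N\leq M/2$, we have
\begin{equation}\label{eq: T}
M/2\leq Th\leq M\qquad\text{and}\qquad T+2\leq 4M/k.
\end{equation}

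\begin{claim}\label{claim: cliques}
If $H$ contains a $k$-clique, then $Q$ contains $T$ disjoint cliques with $h$ vertices each.
\end{claim}

\begin{proof}
Let $K$ be a $k$-clique of $H$. Every translate $z+f(K)$ is a $k$-clique of $Q$. Suppose we have already chosen at most $T-1$ disjoint $h$-cliques. They cover fewer than $M/2$ vertices. For a uniformly random $z$, the expected number of uncovered vertices in $z+f(K)$ is then greater than $k/2$. So some translate has at least $h$ uncovered vertices, and any $h$ of them form the next clique.
\end{proof}

\begin{claim}\label{claim: sparse}
If $H$ is $(k,\delta)$-sparse, then $e_Q(U)\leq8\delta^{1/5}(|U|+k)^2$ for every $U\subseteq V(Q)$.
\end{claim}

\begin{proof}
Since $H$ has an edge, $\delta\binom k2\geq1$, and so
\begin{equation}\label{eq: k}
1/k\leq\delta^{1/2}.
\end{equation}

We first show that $e_Q(U)\leq4\delta^{1/5}k^2$ whenever $|U|=k$. Let $\theta=\delta^{2/5}$, and call a copy \emph{heavy} if it contains at least $\theta k+1$ vertices of $U$. A heavy copy contains at least $\theta^2k^2$ ordered pairs of distinct vertices of $U$, and every such pair lies in at most two copies. Hence there are at most $2/\theta^2$ heavy copies. Every copy induces a graph isomorphic to $H$ and contains at most $k$ vertices of $U$, so it contains at most $\delta k^2/2$ edges of $Q[U]$. In total, at most $\delta k^2/\theta^2=\delta^{1/5}k^2$ edges of $Q[U]$ lie in heavy copies.

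Let $Q'$ be obtained from $Q[U]$ by deleting these edges, and consider distinct vertices $x,y\in U$. If $w$ is a common neighbor of $x$ and $y$ in $Q'$, then a copy that contains $x$, $y$ and $w$ cannot be heavy, because the edge $xw$ was not deleted. Such a copy has fewer than $\theta k$ vertices of $U\setminus\{x,y\}$. By Observation~\ref{obs: copies}, the vertices $x$ and $y$ thus have at most $4+2\theta k$ common neighbors in $Q'$.

Let $\Delta$ be the average degree of $Q'$. Counting ordered paths of length two and using convexity, we get
\[
k\Delta(\Delta-1)\leq\sum_{w\in U}\deg_{Q'}(w)\left(\deg_{Q'}(w)-1\right)\leq k^2(4+2\theta k).
\]
Hence $\Delta\leq1+2\sqrt k+\sqrt{2\theta}\cdot k$. By (\ref{eq: k}), $1\leq\sqrt k\leq\delta^{1/4}k\leq\delta^{1/5}k$, and so $\Delta\leq5\delta^{1/5}k$. Altogether, $e_Q(U)\leq\delta^{1/5}k^2+\Delta k/2\leq4\delta^{1/5}k^2$.

If $|U|<k$, then the same bound follows by extending $U$ to a set of $k$ vertices. If $|U|>k$, then averaging over the $k$-element subsets of $U$ gives
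\[
e_Q(U)\leq\frac{|U|(|U|-1)}{k(k-1)}\cdot4\delta^{1/5}k^2\leq8\delta^{1/5}|U|^2.\qedhere
\]
\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm: bipartite}}\label{subsec: finish}

The graph $G$ is the disjoint union of two bipartite graphs $G_1$ and $G_2$.
\begin{itemize}
\item The vertex set of $G_1$ is $V(Q)\times\{0,1\}$. Its edges join $(x,0)$ to $(y,1)$ whenever $x$ and $y$ are adjacent in $Q$.
\item The vertex set of $G_2$ is $[T]\times[h]\times\{0,1\}$. Its edges join $(i,j,0)$ to $(i',j',1)$ whenever $i\neq i'$.
\end{itemize}
By (\ref{eq: T}), $G$ has $2M+2Th\leq4M$ vertices, and it can be constructed efficiently.

\paragraph{Case 1: $H$ contains a $k$-clique.}
Let $\{x_{i,1},\ldots,x_{i,h}\}$, for $i\in[T]$, be the cliques given by Claim~\ref{claim: cliques}. For $i\in[T]$ and $j\in[h]$, define
\[
S_{i,j}=\{(x_{i,j},0),\ (x_{i,j},1),\ (i,j,0),\ (i,j,1)\}.
\]
These sets are disjoint and independent. Two distinct sets $S_{i,j},S_{i',j'}$ are joined by an edge of $G_2$ if $i\neq i'$, and by an edge of $G_1$ if $i=i'$. Observation~\ref{obs: extend} and (\ref{eq: T}) give $\psi(G)\geq Th\geq M/2$.

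\paragraph{Case 2: $H$ is $(k,\delta)$-sparse.}
If an independent set of $G_2$ meets both sides of $G_2$, then all of its vertices have the same first coordinate. So the two sides of $G_2$, together with the $T$ sets $\{i\}\times[h]\times\{0,1\}$, form a family of containers for $G_2$. None of these $T+2$ sets spans an edge. By adding $V(G_1)$ to each of them, we obtain a family of containers for $G$.

Let $V_1,\ldots,V_{T+2}$ be the disjoint sets that Lemma~\ref{lem: containers} provides for this family. Let $U_i$ be the set of all $x\in V(Q)$ such that $(x,0)$ or $(x,1)$ lies in $V_i$. Then $\sum_i|U_i|\leq2M$. All edges of $G[V_i]$ belong to $G_1$, so Claim~\ref{claim: sparse} gives
\[
2e_G(V_i)\leq4e_Q(U_i)\leq32\delta^{1/5}(|U_i|+k)^2.
\]
Using (\ref{eq: T}) and (\ref{eq: k}), we conclude that
\[
\psi(G)\leq(T+2)+6\delta^{1/10}\sum_{i=1}^{T+2}(|U_i|+k)\leq\frac{4M}{k}+6\delta^{1/10}(2M+4M)\leq40\delta^{1/10}M.
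\]
This proves Theorem~\ref{thm: bipartite}.

\end{document}
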